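\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}\newcommand{\fz}{\mathfrak z}
\newcommand{\DD}{\mathbb D}\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathcal D}\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}\newcommand{\one}{\mathbf 1}
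\newcommand{\ad}{\operatorname{ad}}\newcommand{\tr}{\operatorname{tr}}

\title[Duflo's Theorem for arbitrary symmetric pairs]{Lattices, denominators, and Duflo's Theorem for arbitrary symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every symmetric pair $\fg=\fk\oplus\fp$ over a field of characteristic zero, the algebra of invariant differential operators is isomorphic to $S(\fp)^\fk$. In finite dimension the same holds for operators on densities of any weight. This is the polynomial conjecture for symmetric pairs; the existence of the Duflo isomorphism is the case of a group. The proof constructs an isomorphism which preserves all Lie lattices over discrete valuation rings. Using reduction modulo primes in place of lattices, we also prove the Corwin--Greenleaf polynomial conjecture for nilpotent homogeneous spaces.
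\end{abstract}
\maketitle

\section{Introduction}

\subsection{Summary for experts}
Bar-Natan, Dancso and Scherich \cite{BDS} deduce Duflo's theorem, the algebra isomorphism $S(\fg)^\fg\cong U(\fg)^\fg$ for a finite dimensional Lie algebra $\fg$, from an identity between knotted spheres. That theorem describes the invariant differential operators on one kind of symmetric space, namely a group. The corresponding description for an arbitrary symmetric pair $\fg=\fk\oplus\fp$,
\begin{equation}\label{eq:main}
S(\fp)^\fk\ \cong\ \big(U(\fg)/U(\fg)\fk\big)^\fk\qquad\text{as algebras},
\end{equation}
is the \emph{polynomial conjecture}, in the form stated in \cite{CT}. The name records the difficulty: the orbit method produces a homomorphism whose values are, a priori, only rational functions.

We prove \eqref{eq:main} by asking for more: an isomorphism that preserves every Lie lattice over every discrete valuation ring. This property survives Mackey's reduction along an abelian ideal, and it removes the denominators which the reduction creates. The reduction ends at a reductive algebra extended by a Heisenberg algebra. There Harish-Chandra's isomorphism is available, and the point is to show that it preserves lattices which are unrelated to the root decomposition.

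\subsection{Introduction for everyone}
Let $\fg$ be a Lie algebra over a field $k$ of characteristic zero, let $\fk$ be a subalgebra, and let $\chi\colon\fk\to k$ be a character. Let $M=U(\fg)\otimes_{U(\fk)}k_\chi$, with generator $\one$, and set
\[
\DD=\DD(\fg,\chi)=\{m\in M: xm=\chi(x)m\text{ for all }x\in\fk\},\qquad (a\one)(b\one)=ab\one .
\]
This algebra is opposite to $\operatorname{End}_\fg M$. It is the algebraic model for the invariant differential operators on a line bundle over $G/K$. A \emph{symmetric pair} is a Lie algebra with an automorphism $\sigma$ such that $\sigma^2=1$; then $\fk$ and $\fp$ denote the $+1$ and $-1$ eigenspaces. If $\sigma$ swaps the summands of $\fh\oplus\fh$ and $\chi=0$, then $\DD=U(\fh)^\fh$ and $S(\fp)^\fk=S(\fh)^\fh$.

In that case the isomorphism is due to Duflo \cite{Du1}. It has since been reproved by deformation quantization \cite{Ko}, extended to Lie algebra cohomology \cite{PT}, and obtained topologically \cite{BDS}. For general symmetric pairs, commutativity of $\DD$ was proved by Lichnerowicz \cite{Li} in the presence of an invariant measure, by Duflo \cite{Du2} for half-densities, and by Cattaneo and Torossian \cite{CT} (see also \cite{CRT}) for all densities. An isomorphism with $S(\fp)^\fk$, for half-densities, is known for reductive pairs \cite{He}, for solvable pairs \cite{Ro}, for pairs with an invariant nondegenerate form that $\sigma$ preserves \cite{To2} or negates \cite{AM}, and for pairs whose generic points have $\sigma$-stable Pukanszky polarizations \cite{To3}. The closest earlier work is that of Torossian \cite{To1}. For a general pair he constructed a homomorphism from $\DD$ to invariant rational functions, and conjectured that its values are polynomials.

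We prove the following.
\begin{itemize}
\item If $\fg$ is finite dimensional with solvable radical $\fr$, then $\DD(\fg,\chi)\cong S(\fp)^\fk$ for every symmetric pair and every $\chi$ vanishing on $\fk\cap[\fg,\fr]$ (Theorem~\ref{thm:finite}). This includes functions and densities of every weight.
\item For $\chi=0$, finite dimensionality is not needed (Theorem~\ref{thm:any}).
\item The Corwin--Greenleaf conjecture \cite{CG} holds: on a nilpotent homogeneous space with commutative $\DD$, the algebra $\DD$ is isomorphic to its classical counterpart (Theorem~\ref{thm:CG}).
\end{itemize}
In finite dimension these are cases of a conjecture of Duflo \cite{Du3} on the centre of $\DD$ for arbitrary homogeneous spaces, which Knop \cite{Kn} proved for reductive $G$ and $K$. We do not settle that conjecture in general. Nor do we give a closed formula for our isomorphism, or compare it with the explicit maps of \cite{Du1,To1}.

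Figure~\ref{fig:plan} shows the plan. Reduction along an abelian ideal and passage to the algebraic hull are standard in the orbit method \cite{Di,Du1,To1}. The new ingredients are the Integrality Statement and its proof for terminal triples. Section~\ref{sec:nilpotent} treats nilpotent groups, and is independent of Sections~\ref{sec:integral}--\ref{sec:duflo}.

\begin{figure}[h]
\[
\begin{array}{c}
\fbox{Harish-Chandra's isomorphism preserves lattices (Section \ref{sec:terminal})}\\[2mm]
\Downarrow\quad\textit{reduction along an abelian ideal (Section \ref{sec:reduction})}\\[2mm]
\fbox{Integrality Statement for algebraic groups (Section \ref{sec:integral})}\\[2mm]
\Downarrow\quad\textit{algebraic hulls, inverse limits}\\[2mm]
\fbox{\textbf{Duflo isomorphism for all symmetric pairs} (Section \ref{sec:duflo})}
\end{array}
\]
\caption{The plan of the proof.}\label{fig:plan}
\end{figure}

\section{Understanding the Integrality Statement}\label{sec:integral}

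\subsection{Operators and symbols}
Until Section~\ref{sec:nilpotent} all fields have characteristic zero, apart from which they are arbitrary. A field in a subscript denotes extension of scalars. For a $\sigma$-stable subspace $V\subset\fg$ we write $V_+=V\cap\fk$ and $V_-=V\cap\fp$, and we use the same signs for the components of a vector.

Put $I=I(\fg)=S(\fp)^\fk$, and let $\beta\colon S(\fp)\to M$ be symmetrization followed by application to $\one$. By the Poincar\'e--Birkhoff--Witt (PBW) theorem $\beta$ is a filtered linear bijection, and $(x-\chi(x))\beta(P)=\beta(\ad_xP)$ for $x\in\fk$. Hence $\beta$ restricts to a linear bijection $I\to\DD$, which is multiplicative up to terms of lower degree.

\subsection{Triples and orders}
A \emph{triple} $(G,\sigma,\chi)$ over $k$ consists of a connected linear algebraic group $G$, an automorphism $\sigma$ with $\sigma^2=1$, and a character $\chi$ of $\fk$ vanishing on $\fk\cap\fn$. Here $\fn$ is the Lie algebra of the unipotent radical $N$ of $G$. Write $K$ for the identity component of $G^\sigma$. Since $K/(K\cap N)$ is reductive, the condition on $\chi$ says that $\chi$ is a linear combination of differentials of algebraic characters of $K_{\bar k}$.

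Let $R$ be either $k$, or a discrete valuation ring containing $\Q$ with fraction field $k$. We call $\chi$ \emph{$R$-bounded} if the coefficients in that linear combination can be chosen integral over $R$. In this case, an \emph{$R$-order} is a $\sigma$-stable $R$-module $\fg_R=\fk_R\oplus\fp_R$ which is spanned by a basis of $\fg$, is closed under the bracket, and satisfies $\chi(\fk_R)\subset R$. We set
\[
M_R=U(\fg_R)\one=\beta(S(\fp_R)),
\]
where the enveloping and symmetric algebras are taken over $R$. Note that $\fg$ itself is a $k$-order.

\subsection{The statement}
\begin{prop}[\textbf{The Integrality Statement}]\label{prop:int}
One can attach to every triple, over every field, a filtered algebra isomorphism $\gamma\colon\DD\to I$ with the following properties.
\begin{enumerate}
\item[(N)] The maps $\gamma$ commute with field extensions and with isomorphisms of triples.
\item[(Z)] If $x\in\fp$ is central in $\fg$, then $\gamma(x\one)=x$.
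\item[(O)] For every $R$-order, $\gamma(\DD\cap M_R)\subset S(\fp_R)$.
\end{enumerate}
\end{prop}

The proof is by induction on $\dim G$, over all fields at once, and occupies the next two sections. Part of the conclusion comes for free.

\begin{lem}\label{lem:free}
Suppose that injective algebra homomorphisms $\gamma\colon\DD\to S(\fp)$ satisfying \textup{(N)} and \textup{(O)} are given for all triples of some dimension. Then each of them is a filtered isomorphism onto $I$.
\end{lem}

\begin{proof}
The group $K(\bar k)$ acts by automorphisms of the triple over $\bar k$, and fixes $\DD=\beta(I)$ pointwise. By (N), $\gamma(\DD)\subset I$.

Extend scalars to $k(t)$, and take $R=k[t]_{(t)}$ and $\fg_R=tR\otimes\fg$. If $u\in\DD$ has degree at most $n$, then $t^nu\in M_R$. By (O), $t^n\gamma(u)\in\bigoplus_jt^jR\otimes S^j(\fp)$, so $\gamma(u)$ has degree at most $n$. The parts of degree at most $n$ in $\DD$ and $I$ have the same finite dimension, so $\gamma$ is onto.
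\end{proof}

\section{Understanding the Reduction Step}\label{sec:reduction}

\subsection{A smaller triple}
Let $\fz_2=\{x\in\fn:[\fn,[\fn,x]]=0\}$, and let $\fv$ be the centre of $\fz_2$. This is a canonical $\sigma$-stable abelian ideal of $\fg$, containing the centre of $\fn$. Call the triple \emph{terminal} if $\fv=0$, or if $\fv$ is a line which lies in $\fp$ and is central in $\fg$. In this section we assume that the triple is not terminal, and that Proposition~\ref{prop:int} holds in lower dimensions.

If $\fv_-=0$, divide $G$ by $\exp\fv$. This changes neither $M$, $\DD$ nor $I$, and it takes an order to an order with the same $\fp_R$. So the map $\gamma$ of the quotient has all the required properties. Assume from now on that $\fv_-\ne0$.

Let $A=S(\fv_-)$, and let $F$ be its fraction field. Let $\nu\colon\fv_F\to F$ be the $F$-linear form which vanishes on $\fv_+$ and is the inclusion $\fv_-\subset F$ on $\fv_-$. Let $G'$ be the identity component of the stabilizer of $\nu$ in $G_F$. It is $\sigma$-stable, with Lie algebra
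\[
\fg'=\fk'\oplus\fp'=\{x\in\fg_F:\nu([x,\fv])=0\}.
\]
Set $G''=G'/\exp(\ker\nu)$. The image of $\fv_F$ in $\fg''$ is a central line in $\fp''$; let $z$ be its generator with $\nu(z)=1$. We have $\dim G''<\dim G$: either $\ker\nu\neq0$, or $\fv$ is a non-central line and $\fg'\ne\fg_F$.

For $x\in\fg_F$ put $\tau(x)=\tr(\ad x_+|_{\fv_-})$. On $\fk$ this is the differential of an algebraic character. Algebraic characters are trivial on unipotent subgroups, so $(\chi-\tau)|_{\fk'}$ descends to a character $\chi''$ of $\fk''$, and $(G'',\sigma,\chi'')$ is a triple over $F$. We denote its objects by $M''$, $\DD''$ and $\gamma''$.

\subsection{The homomorphism}
Since $\fv$ acts locally nilpotently on $U(\fg)$, the nonzero elements of $A$ form an Ore set. Let $U^{\rm loc}$ and $M^{\rm loc}=F\otimes_AM$ be the localizations of $U(\fg)$ and $M$. By PBW, $M$ is free over $A$, so $M\subset M^{\rm loc}$. Fix a basis $v_l$ of $\fv_-$, with dual basis $v_l^*$, and write $\partial_l=\partial/\partial v_l$. In $U^{\rm loc}$ we have
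\begin{equation}\label{eq:comm}
[x,b]=\sum_l(\partial_lb)\,[x,v_l]\qquad(x\in\fg,\ b\in F).
\end{equation}
Let $\cN=\{m\in M^{\rm loc}:\fv_+m=0\}$. This is an $F$-subspace containing $\DD$. For $x=\sum a_i\otimes x_i\in\fg_F$, put $\hat x=\sum a_ix_i\in U^{\rm loc}$.

\begin{lem}\label{lem:action}
The operators $\hat x-\tau(x)$, for $x\in\fg'$, define an $F$-linear representation of $\fg''$ on $\cN$. The element $z$ acts as the identity, and $\fk''$ acts on $\one$ by $\chi''$.
\end{lem}

\begin{proof}
For $v\in\fv_F$, the operator $\hat v$ acts on $\cN$ by $\nu(v)$. Let $x\in\fg'$. For $w\in\fv$, the commutator $[\hat x,w]=\widehat{[x,w]}$ therefore kills $\cN$. It follows that $\hat x$ preserves $\cN$ and, by \eqref{eq:comm}, is $F$-linear there.

Write $x=\sum a_i\otimes x_i$, and let $y=\sum b_j\otimes y_j\in\fg'$. Put $w_l=[x_-,v_l]\in(\fv_+)_F$. Since $\widehat{[x_+,v_l]}=\nu([x,v_l])=0$, formula \eqref{eq:comm} gives
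\[
\hat x\hat y=\sum_{i,j}a_ib_jx_iy_j+\sum_{l,j}(\partial_lb_j)\,\hat w_l\,y_j .
\]
On $\cN$ the operator $\hat w_ly_j$ is the scalar $\nu([w_l,y_j])$. So the last sum acts by $\sum_l\nu([w_l,\partial_ly])$, where $\partial_ly=\sum_j\partial_lb_j\otimes y_j$. For $w\in\fv_+$, differentiating the identity $\nu([w,y])=0$ gives
\[
\nu([w,\partial_ly])=v_l^*([y_-,w]).
\]
Both sides are $F$-linear in $w$, so we may take $w=w_l$. Thus the last sum acts by $\tr(\ad y_-\ad x_-|_{\fv_-})$. Antisymmetrizing, and using $\tau([x_+,y_+])=0$, we find that on $\cN$
\[
[\hat x,\hat y]=\widehat{[x,y]}-\tau([x,y]).
\]
So we have a representation of $\fg'$. In it $\fv_F$ acts by $\nu$, and $\hat x\one=\chi(x)\one$ for $x\in\fk'$. The remaining claims follow.
\end{proof}

\begin{lem}\label{lem:phi}
The resulting map $\phi\colon M''/(z-1)M''\to\cN$, $\one\mapsto\one$, is bijective.
\end{lem}

\begin{proof}
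Filter $M^{\rm loc}$ by giving $F$ degree zero and $\fp$ degree one. The associated graded space is $S(\fp_F/(\fv_-)_F)$. An element $w\in\fv_+$ lowers the degree by one, and acts on symbols as the derivation $x\mapsto\nu([w,x])$. The joint kernel of these derivations is $S(\fp'/(\fv_-)_F)$, so the symbols of elements of $\cN$ lie in this subalgebra. The subalgebra is also the associated graded space of $M''/(z-1)M''$, and $\hat x_1\cdots\hat x_n\one$ has symbol $x_1\cdots x_n$ for $x_i\in\fp'$. So $\phi$ is bijective on associated graded spaces.
\end{proof}

The right action of $\DD$ on $M$ extends to $M^{\rm loc}$ and commutes with $U^{\rm loc}$. Hence $\DD$ acts on $\cN$ by $\fg''$-endomorphisms, and $\phi^{-1}$ embeds $\DD$ in the algebra of $\chi''$-eigenvectors of $M''/(z-1)M''$.

That algebra is $\DD''/(z-1)\DD''$. Indeed, $\beta$ commutes with multiplication by $z$. An element of degree at most $n$ in $S(\fp'')/(z-1)$ has a unique homogeneous lift of degree $n$, and the lift of an invariant is invariant. By (Z), $\gamma''$ passes to the quotient by $z-1$. We define $\gamma$ to be the composite of injective homomorphisms
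\[
\DD\xrightarrow{\ \phi^{-1}\ }\DD''/(z-1)\xrightarrow{\ \gamma''\ }S(\fp'')/(z-1)\ \subset\ S(\fp_F)/(v-\nu(v):v\in\fv_-)=F\otimes_AS(\fp).
\]
The construction involves no choices, so (N) holds. A central $x\in\fp$ lies in $\fp'$ and has central image in $\fg''$, so (Z) holds too.

\subsection{Removing the denominators}
\begin{lem}
For every $R$-order, $\gamma(\DD\cap M_R)\subset S(\fp_R)$. In particular, taking $R=k$, the map $\gamma$ has values in $S(\fp)$.
\end{lem}

\begin{proof}
The module $\fv_-\cap\fp_R$ is a direct summand of $\fp_R$; take the $v_l$ to be a basis of it. The ring $A_R=R[v_1,v_2,\dots]$ is factorial, and both $S(\fp_R)$ and $M_R$ are free over it. So it suffices to prove that
\begin{equation}\label{eq:goal}
\gamma(u)\in R'\otimes_{A_R}S(\fp_R)\qquad(u\in\DD\cap M_R)
\end{equation}
for each localization $R'$ of $A_R$ at a prime of height one. Such an $R'$ is a discrete valuation ring with fraction field $F$, and is stable under the $\partial_l$. By \eqref{eq:comm}, the module $M_{R'}=R'\otimes_{A_R}M_R$ is stable under $\fg_R$.

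Let $\fg'_{R'}=\fg'\cap(R'\otimes_R\fg_R)$, and let $\fg''_{R'}$ be the sum of its image in $\fg''$ and $R'z$. The character $\chi''$ is $R'$-bounded, and $\chi$ and $\tau$ are integral on $\fk_R$. As $z$ is central, $\fg''_{R'}$ is an $R'$-order.

We claim that $\cN\cap M_{R'}$ is spanned over $R'$ by the vectors $\hat x_1\cdots\hat x_n\one$ with $x_i\in\fp'_{R'}$. These vectors do lie in $\cN\cap M_{R'}$. The symbol of any element of $\cN\cap M_{R'}$ has coefficients in $R'$ and lies in $S(\fp'/(\fv_-)_F)$. Since $\fp'_{R'}$ is a direct summand of $R'\otimes_R\fp_R$, this symbol is an $R'$-combination of the symbols of those vectors. Subtracting, the claim follows by induction on the degree.

Thus $\phi^{-1}(u)$ is the class of $\beta(Q)$ for some $Q\in S(\fp''_{R'})$. Because $z\in\fp''_{R'}$, we may take $Q$ homogeneous, and then it is invariant. Property (O) for $\gamma''$ gives $\gamma''(\beta Q)\in S(\fp''_{R'})$. Setting $z=1$ yields \eqref{eq:goal}.
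\end{proof}

\section{Understanding Terminal Triples}\label{sec:terminal}

\subsection{Harish-Chandra's isomorphism}
We recall the classical facts that we use. Let $L$ be a connected reductive group with an automorphism $\sigma$, $\sigma^2=1$, over an algebraically closed field. Choose a Cartan subspace $\fa\subset\fl_-$, and write $\fl=\fm\oplus\fa\oplus\bigoplus_\alpha\fl_\alpha$ for the restricted root decomposition, with $\fm\subset\fl_+$. View $\fa^*$ as a subspace of $\fl^*$ by means of this decomposition. Let $W$ be the little Weyl group, $\fu$ the sum of the positive root spaces, and $\rho$ half the sum of the positive roots with multiplicities.
\begin{itemize}
\item Cartan subspaces are conjugate under $(L^\sigma)^\circ$, the translates of $\fa^*$ are dense in $\fl_-^*$, and restriction is an isomorphism $I(\fl)\to S(\fa)^W$ \cite{KR}.
\item Let $\psi$ be a character of $\fl_+$. For $u\in\DD(\fl,\psi)$ there is a unique $u_\fa\in S(\fa)$ with $u\in u_\fa\one+\fu M$. The map $u\mapsto u_\fa(\,\cdot+\rho)$ is an algebra isomorphism onto $S(\fa)^W$, and does not depend on the positive system. See \cite[Ch.~II, \S5]{He} for $\psi=0$, and \cite{Sh} or \cite[Part I, Ch.~5]{HS} in general.
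\end{itemize}
The references work over $\mathbb C$. The pair $(L,\sigma)$ has a model over $\bar\Q$ and the map is polynomial in $\psi$, so the statements hold over any algebraically closed field. Together they give an isomorphism $\gamma_L\colon\DD(\fl,\psi)\to I(\fl)$ which depends on no choices. By Galois descent it is defined over any field of definition of $(L,\sigma,\psi)$.

\subsection{The homomorphism}
If $\fv=0$ then $G$ is reductive, and we put $\gamma=\gamma_G$. Properties (N) and (Z) are clear. Property (O) will follow from the case of $G\times\mathbb G_a$, with $\sigma=-1$ on the second factor. So assume that $\fv=kz$, with $z\in\fp$ central.

Then $\fn$ has centre $kz$, and the bracket is a symplectic form on $\fz_2/kz$. Hence $\fn=\fz_2+\fc$, where $\fc$ is the centralizer of $\fz_2$ in $\fn$. The ideal $\fc/kz$ of the nilpotent algebra $\fn/kz$ meets the centre $\fz_2/kz$ trivially, so it is zero. Thus $\fn$ is a Heisenberg algebra, possibly equal to $kz$.

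Choose a $\sigma$-stable complement $V$ of $kz$ in $\fn$, and write $[v,w]=\omega(v,w)z$. The subspaces $V_+$ and $V_-$ are Lagrangian. Since $N$ permutes the complements of $kz$ transitively, the stabilizer of $V$ in $G$ is a central extension of $G/N$ by $\exp(kz)$. It has a unique Levi subgroup $L$, which is $\sigma$-stable, and
\[
\fg=\fl\oplus V\oplus kz .
\]
Any two choices of $V$ are conjugate under $\exp V_+\subset K$.

Let $\cW=U(\fn)[z^{-1}]$. For $x\in\fl$, let $\theta(x)\in\cW$ be the unique element which is $z^{-1}$ times a symmetrized quadratic in $V$, and satisfies $[\theta(x),v]=[x,v]$ for $v\in V$. The map $x\mapsto x-\theta(x)$ is a Lie homomorphism whose image commutes with $\cW$. It identifies $U(\fg)[z^{-1}]$ with $U(\fl)\otimes\cW$. For $x\in\fl_+$ we have $\theta(x)\equiv\frac12\tr(\ad x|_{V_-})$ modulo $\cW V_+$. Therefore
\begin{equation}\label{eq:weil}
M[z^{-1}]=M(\fl,\psi)\otimes\cW/\cW V_+,\qquad \psi(x)=\chi(x)-\tfrac12\tr(\ad x|_{V_-}).
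\end{equation}
The vectors killed by $V_+$ in $\cW/\cW V_+=S(V_-)[z^{\pm1}]$ form $k[z^{\pm1}]$. So $\DD[z^{-1}]=\DD(\fl,\psi)[z^{\pm1}]$.

On the classical side, each orbit of $\exp V_+$ in $\{z\neq0\}\subset\fp^*$ meets the annihilator of $V_-$ exactly once. So setting $V_-$ to zero identifies $I[z^{-1}]$ with $I(\fl)[z^{\pm1}]$. With these identifications $\gamma_L$ gives an injective homomorphism
\[
\gamma\colon\DD\to I[z^{-1}].
\]
It does not depend on $V$, because $K$ fixes $\DD$ and $I$, so (N) holds. A central element of $\fp$ lies in $\fl\oplus kz$ and its component in $\fl$ is killed by $\theta$, so (Z) holds.

\subsection{An estimate}
Suppose for now that the ground field is algebraically closed, and let $\fb=\fa\oplus kz$. We view $\fb^*$ as the space of linear forms on $\fg$ vanishing on $V$, on $\fm$ and on the root spaces. By a \emph{weight} we mean a weight $\mu\in\fb^*$ of $\fb$ on $\fg$; note that $\mu(z)=0$. Write $\partial_\mu$ for the derivative on $\fb^*$ in the direction $\mu$. Let $h_\alpha\in\fa$ be dual to the root $\alpha$ under the Killing form $(\cdot,\cdot)$ of $[\fl,\fl]$. The number $\alpha(h_\alpha)$ is rational and nonzero.

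\begin{lem}\label{lem:estimate}
Let the ground field be an algebraically closed field $E$, with a non-archimedean absolute value whose valuation ring $O$ contains $\Q$. Assume that $\chi$ is an $O$-linear combination of differentials of characters of $K$. Let $\lambda\in\fb^*$ with $\lambda(z)\neq0$, and let $P\in I$. Suppose that
\begin{equation}\label{eq:hyp}
|\lambda(h_\alpha)|\ge1\qquad\text{and}\qquad|(\partial_{\mu_1}\cdots\partial_{\mu_n}P)(\lambda)|\le1
\end{equation}
for all roots $\alpha$, all $n\ge0$ and all weights $\mu_i$. Then $|\gamma(\beta P)(\lambda)|\le1$.
\end{lem}

\begin{proof}
\emph{Normalizations.} The common kernel of the weights in $\fa$ is a central direct factor of $\fg$, and all our maps are linear over its symmetric algebra. Evaluating it at $\lambda$, we may assume that the weights span $\fa^*$. We also rescale $z$ so that $\lambda(z)=1$, and work modulo $z-1$.

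Choose a $\bar\Q$-form of $(L,\sigma,\fa)$, and of $V$ as a module over the reductive group $L\rtimes\langle\sigma\rangle$. We may assume that $\omega$ is also defined over $\bar\Q$. Indeed, some symplectic form $\omega_1$ defined over $\bar\Q$ is $L$-invariant and negated by $\sigma$. Then $\omega=\omega_1(T\cdot,\cdot)$, with $T$ self-adjoint and commuting with $L$ and $\sigma$. A square root of $T$ which is a polynomial in $T$ carries one form to the other.

A subscript $O$ will denote the $O$-span of the $\bar\Q$-form. Then $\omega$ is a perfect pairing on $V_O$, the character $\psi$ is integral on $(\fl_+)_O$, and the weights span $\fa_O^*$.

\smallskip
\emph{A lattice adapted to $\lambda$.} Choose $c_\alpha=c_{-\alpha}\in E$ with $|c_\alpha|^2=|\lambda(h_\alpha)|$, and put
\[
\fw=\fm_O\oplus\fa_O\oplus\bigoplus_\alpha c_\alpha^{-1}(\fl_\alpha)_O .
\]
(Lattices of this shape are familiar from the representation theory of $p$-adic groups \cite{Yu}.) Since $|c_\alpha|\ge1$, we have $\fw\subset\fl_O$ and $|c_{\alpha+\alpha'}|\le\max(|c_\alpha|,|c_{\alpha'}|)\le|c_\alpha c_{\alpha'}|$. So $\fw$ is closed under the bracket. Moreover
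\[
\lambda([e,e'])=(e,e')\,\lambda(h_\alpha)\qquad(e\in\fl_\alpha,\ e'\in\fl_{-\alpha}),
\]
so $\lambda([\fw,\fw])\subset O$. Write $x^\circ=x-\lambda(x)$. Then $[x^\circ,y^\circ]=[x,y]^\circ+\lambda([x,y])$, and hence $O\oplus\fw^\circ$ is a Lie algebra over $O$.

\smallskip
\emph{The polynomial $P$ is integral.} Let $\mathcal P\subset S(\fp)/(z-1)$ be the polynomial ring over $O$ generated by $\fa_O^\circ$ and by
\[
X=\bigoplus_{\alpha>0}c_\alpha^{-1}(1-\sigma)(\fl_\alpha)_O\oplus(V_-)_O .
\]
We claim that $P\in\mathcal P$. By \eqref{eq:hyp} and Taylor's formula, the part of $P$ not involving $X$ lies in $\mathcal P$. Let
\[
Y=\bigoplus_{\alpha>0}c_\alpha^{-1}(1+\sigma)(\fl_\alpha)_O\oplus(V_+)_O\ \subset\ \fk .
\]
For $y\in Y$, the derivation $\ad y$ kills $P$ and preserves $\mathcal P$. On a generator $x^\circ$ its constant term is $\lambda([y,x])$, which vanishes for $x\in\fa$. The pairing $\lambda([y,x])$ between $Y$ and $X$ is perfect over $O$. To see this, note that distinct summands are orthogonal, that on $V$ the pairing is $\omega$, and that
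\[
\lambda([e+\sigma e,\,e'-\sigma e'])=-2\,(e,\sigma e')\,\lambda(h_\alpha)\qquad(e,e'\in\fl_\alpha).
\]

If $P\notin\mathcal P$, choose $\epsilon$ with $|\epsilon|<1$ so that $\epsilon P$ lies in $\mathcal P$ and has nonzero reduction modulo the maximal ideal of $O$. Every monomial of the reduction involves $X$. But its homogeneous part of lowest degree is killed by the constant parts of the derivations $\ad y$, that is, by all partial derivatives in the variables $X$. This is impossible in characteristic zero, and the claim follows.

\smallskip
\emph{The projection is integral.} Symmetrization commutes with translation by scalars. So $\beta(P)$ is obtained by applying to $\one$ an element of the $O$-algebra generated by $\fw^\circ$ and $V_O$. Since $\omega$ is perfect on $V_O$, the elements of $\theta(\fw)$ lie in the $O$-algebra generated by $V_O$. Hence, under \eqref{eq:weil}, $\beta(P)=u\otimes1$, where $u\in M(\fl,\psi)$ is obtained by applying to $\one$ an element of the $O$-algebra generated by $\fw^\circ$.

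Now $\fw=(\fw\cap\fu)\oplus\fa_O\oplus\fw_+$. The form $\lambda$ vanishes on the outer summands, and $\psi$ is integral on the last. Reordering monomials in the Lie algebra $O\oplus\fw^\circ$, we see that $u_\fa$ is a polynomial in $\fa_O^\circ$ with coefficients in $O$. Since $\rho\in\fa_O^*$, we get $\gamma(\beta P)(\lambda)=u_\fa(\lambda+\rho)\in O$.
\end{proof}

\subsection{Removing the denominators}
It remains to show that an arbitrary order forces \eqref{eq:hyp} at the generic point. The reason is that eigenvalues of operators preserving a lattice are integral.

\begin{lem}
For every $R$-order, $\gamma(\DD\cap M_R)\subset S(\fp_R)$. In particular $\gamma$ has values in $S(\fp)$.
\end{lem}

\begin{proof}
Let $P\in I\cap S(\fp_R)$, and scale $z$ to be part of a basis of $\fp_R$. The ring $S(\fp_R)$ is factorial. The only primes $\varpi$ at which $\gamma(\beta P)$ can have a pole are $z$ and, if $R\neq k$, a uniformizer of $R$. Fix such a $\varpi$, and let $R'$ be the localization of $S(\fp_R)$ at it. Extend the valuation of $R'$ to an algebraic closure $E$ of the fraction field, with valuation ring $O$. Write $\fg_O=O\otimes_R\fg_R$, and likewise $\fp_O$. Regard the inclusion $\fp\subset E$ as a point $f\in\fp_E^*$, so that $Q(f)=Q$ for every polynomial $Q$. We must show that $|\gamma(\beta P)(f)|\le1$.

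For $\eta\in\fp_E^*$, let $D_\eta$ be the $k$-derivation of $E$ with $D_\eta f=\eta$. We claim that
\begin{equation}\label{eq:der}
|D_\eta a|\le|a|\quad\text{for all }a\in E,\qquad\text{if }\eta(\fp_O)\subset O\text{ and }\eta(z)=0 .
\end{equation}
By linearity we may assume $\eta\in\fp_R^*$. Then $D_\eta$ preserves $R'$ and kills $\varpi$, so it preserves $R'[\varpi^{1/e}]$ for every $e$. The residue characteristic is zero. So by Abhyankar's lemma, for suitable $e$, the element $a$ lies in the fraction field of a discrete valuation ring $R''\subset O$ which is a localization of an \'etale $R'[\varpi^{1/e}]$-algebra. Derivations extend to such algebras, so $D_\eta$ preserves $R''$. If $a\ne0$, it is a unit of $R''$ times a power of $\varpi^{1/e}$, and \eqref{eq:der} follows.

Choose $\fb$ over $\bar k\subset E$. The $K$-translates of $\fb^*$ are dense in $\fp^*$ and $f$ is generic. So $f=g\lambda$ for some $g\in K(E)$ and $\lambda\in\fb_E^*$, and $\lambda(z)=z\neq0$.

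Let $\mu$ be a weight. If $H\in\fb_E$ and $gH\in\fp_O$, then $\ad(gH)$ preserves $\fg_O$, so its eigenvalue $\mu(H)$ lies in $O$. Since $g\fb_E\cap\fp_O$ is a direct summand of $\fp_O$, there is $\eta\in\fp_E^*$ with $\eta(\fp_O)\subset O$ and
\[
\eta(gH)=\mu(H)\qquad\text{for all }H\in\fb_E .
\]
In particular $\eta(z)=0$. Applying $D_\eta$ to $f=g\lambda$ gives
\[
g^{-1}\eta=D_\eta\lambda+y\cdot\lambda,\qquad\text{where }y=g^{-1}D_\eta g\in\fk_E .
\]
The last term vanishes on $\fb$, because $\lambda([\fb,\fg])=0$. Hence $D_\eta\lambda=\mu$. For every polynomial $Q$ on $\fb^*$ with coefficients in $\bar k$, inequality \eqref{eq:der} now gives
\[
|(\partial_\mu Q)(\lambda)|=|D_\eta(Q(\lambda))|\le|Q(\lambda)| .
\]
Taking $Q=h_\alpha$ and $\mu=\alpha$ gives the first inequality of \eqref{eq:hyp}. The second follows by iteration, starting from $|P(\lambda)|=|P(f)|\le1$. Elements integral over $R$ lie in $O$, so Lemma~\ref{lem:estimate} applies. As $\gamma(\beta P)$ is $K$-invariant, $|\gamma(\beta P)(f)|=|\gamma(\beta P)(\lambda)|\le1$.
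\end{proof}

Together with Section~\ref{sec:reduction} and Lemma~\ref{lem:free}, this proves Proposition~\ref{prop:int}.

\section{The Duflo Isomorphism}\label{sec:duflo}

\subsection{Finite dimensional pairs}
\begin{thm}[\textbf{The polynomial conjecture}]\label{thm:finite}
Let $\fg=\fk\oplus\fp$ be a finite dimensional symmetric pair over a field of characteristic zero, with solvable radical $\fr$. Let $\chi$ be a character of $\fk$ vanishing on $\fk\cap[\fg,\fr]$. Then there is an algebra isomorphism
\[
\D\colon S(\fp)^\fk\longrightarrow\DD(\fg,\chi),\qquad \D(P)=\beta(P)+\text{terms of lower degree}.
\]
It can be chosen to map $S(\fq)^\fk$ onto $\beta(S(\fq)^\fk)$ for every $\fk$-submodule $\fq\subset\fp$.
\end{thm}

\begin{proof}
Take the sum of a faithful representation of $\fg$ and a semisimple representation with kernel $[\fg,\fr]$, and add to it its twist by $\sigma$. Then $\sigma$ is induced by conjugation in the general linear group. Let $\tilde G$ be the algebraic hull of $\fg$ there; we use the standard properties of hulls from \cite[\S7]{Bo}. The unipotent radical of $\tilde G$ acts trivially on the semisimple summand, so $\fg\cap\tilde\fn\subset[\fg,\fr]$.

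The algebra $\tilde\fk$ is the hull of $\fk$. Indeed, the hull of an element of $\fp$ is a commutative group on which $\sigma$ acts by inversion, so its Lie algebra lies in $\tilde\fp$. These Lie algebras and the hull of $\fk$ span a space containing $\fg\supset[\tilde\fg,\tilde\fg]$. That space is thus a subalgebra generated by algebraic subalgebras, so it is $\tilde\fg$.

It follows that $[\tilde\fk,\tilde\fk]=[\fk,\fk]$, and that $\chi$ extends to a character of $\tilde\fk$ vanishing on $\tilde\fk\cap\tilde\fn$. This gives a triple, with $M\subset\tilde M$ and $S(\fq)^\fk=\tilde I\cap S(\fq)$. Let $\gamma$ be its isomorphism, and put $T=\gamma\beta\colon\tilde I\to\tilde I$.

Over $R=k[t]_{(t)}$, apply (O) to the order $R\otimes(\fk\oplus\fq)+tR\otimes\tilde\fg$. For $P\in S(\fq)^\fk$ it shows that $T(P)\in S(R\fq+tR\tilde\fp)$. Since $T(P)$ has coefficients in $k$, it lies in $S(\fq)$. So the injective filtered map $T$ preserves $S(\fq)^\fk$, and is bijective on each of its filtered pieces. Its associated graded map $T_0$ is an algebra automorphism of $\tilde I$, which also preserves each $S(\fq)^\fk$. The restriction of $\gamma^{-1}T_0=\beta T^{-1}T_0$ to $S(\fp)^\fk$ is the required map $\D$.
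\end{proof}

Elements of $[\fg,\fr]$ act nilpotently on $\fg$, so the theorem applies to every multiple of $\tr(\ad(\cdot)|_\fp)$, that is, to densities of every weight. Some condition on $\chi$ is necessary. If $\fg$ is a Heisenberg algebra, $\fk$ is its centre and $\chi\neq0$, then $\DD$ is a Weyl algebra.

\subsection{Arbitrary dimension}
\begin{thm}\label{thm:any}
For every symmetric pair over a field of characteristic zero, of any dimension, there is an algebra isomorphism $\D\colon S(\fp)^\fk\to(U(\fg)/U(\fg)\fk)^\fk$ with $\D(P)=\beta(P)+$ terms of lower degree.
\end{thm}

\begin{proof}
For $P\in I$, the smallest subspace $\fq\subset\fp$ with $P\in S(\fq)$ is finite dimensional and $\fk$-stable. So $I$ is the directed union of the finite dimensional spaces $I_i=S^{\le n}(\fq)^\fk$, where $i=(\fq,n)$ runs over finite dimensional $\fk$-submodules $\fq$ and integers $n\geq 0$. Write $P\star Q=\beta^{-1}(\beta(P)\beta(Q))$. Let $X_i$ be the set of linear maps $T\colon I_i\to I_i$ such that $T-1$ lowers degrees, $T(I_j)\subset I_j$ for $j\le i$, and
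\[
T(P\star Q)=T(P)T(Q)\qquad\text{whenever }\deg P+\deg Q\le n .
\]
Dividing the subalgebra $\fk\oplus\fq$ by the kernel of the action of $\fk$ on $\fq$ gives a finite dimensional pair with operator algebra $\beta(S(\fq)^\fk)$. So $X_i\neq\emptyset$ by Theorem~\ref{thm:finite}. It suffices to show that $\varprojlim X_i\neq\emptyset$, for an element $T$ of the limit gives $\D=\beta T^{-1}$.

The same conditions, with the ordinary product in place of $\star$, define a unipotent algebraic group $H_i$. The group $H_i(k)$ acts simply transitively on $X_i$, compatibly with restriction. Call a subset of $X_i$ \emph{closed} if it is empty or is an orbit of the $k$-points of an algebraic subgroup. In characteristic zero unipotent groups are connected, and a surjection between them is surjective on $k$-points. Hence closed sets are stable under intersection and satisfy the descending chain condition, and the restriction maps have closed fibres and take closed sets to closed sets. An inverse system of nonempty sets with these properties has nonempty limit \cite[Ch.~III, \S7.4, Theorem~1]{Bou}.
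\end{proof}

One may ask for a proof by diagrams, in the spirit of \cite{BDS}. Such a proof would also apply to Lie superalgebras, and there \eqref{eq:main} is false. For the pair $(\mathfrak{osp}(2|2),\mathfrak{osp}(1|2))$, the Harish-Chandra theorem of \cite{Al,RSSS} identifies $\DD$ with $\{q\in\mathbb C[a]:q(1)=q(-1)\}$, the ring of a nodal curve. Its associated graded algebra $S(\fp)^\fk$ is $\mathbb C[a^2,a^3]$, the ring of a cuspidal curve.

\section{Beyond Symmetric Pairs: Nilpotent Groups}\label{sec:nilpotent}

Let $\fg$ be a finite dimensional nilpotent Lie algebra over a field $k$ of characteristic zero. Let $\fh$ be any subalgebra and $\chi$ any character of $\fh$. Define $M$ and $\DD$ as in the introduction, with $\fh$ in place of $\fk$. Their classical counterparts are
\[
C=S(\fg)/(x-\chi(x):x\in\fh),\qquad I=C^\fh ,
\]
and $I$ inherits a Poisson bracket from $S(\fg)$.

\begin{thm}\label{thm:CG}
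If $\DD$ is commutative and the Poisson bracket of $I$ vanishes, then $\DD\cong I$ as algebras.
\end{thm}

Consider a unitary character of a connected subgroup of a simply connected real nilpotent Lie group. Then both hypotheses are equivalent to finiteness of the multiplicities in the induced representation \cite{CG,FLMM}. So the theorem is the polynomial conjecture of Corwin and Greenleaf \cite{CG}; see \cite{Ba} for an approach by deformation quantization.

There is no analogue of $\beta$ here, and we compare the two sides in positive characteristic instead. The idea of reading a classical object off $p$-th powers comes from work on Weyl algebras by Tsuchimoto \cite{Ts} and by Belov-Kanel and Kontsevich \cite{BK}.

\subsection{The Frobenius correspondence}
Fix a basis of $\fg$ extending a basis of $\fh$, and let $u\in\DD$ and $P\in I$. All these data are defined over a finitely generated subring $\Lambda\subset k$ in which $(\dim\fg)!$ is invertible. Let $\kappa$ be the residue field of $\Lambda$ at a maximal ideal, and let $p>\dim\fg$ be its characteristic.

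Brackets of length $p$ vanish in $\fg_\kappa$. So $x^p$ is central in $U(\fg_\kappa)$ for $x\in\fg_\kappa$, and $x\mapsto x^p$ is additive by Jacobson's formula. This map extends to a ring homomorphism $\Phi$ from $S(\fg_\kappa)$ to the centre of $U(\fg_\kappa)$, raising scalars to the $p$-th power. For $x\in\fh_\kappa$ the element $\Phi(x-\chi(x))$ kills $\one$, so $\Phi(P)\one\in M_\kappa$ is well defined. By PBW, looking at leading terms,
\begin{equation}\label{eq:nonzero}
u\neq0\text{ in }M_\kappa\ \Longrightarrow\ u^p\neq0,\qquad\qquad P\neq0\text{ in }C_\kappa\ \Longrightarrow\ \Phi(P)\one\neq0 .
\end{equation}

Write $u\sim P$ if, for some $\Lambda$, we have $u^p=\Phi(P)\one$ at every maximal ideal. The condition persists when $\Lambda$ is enlarged, so it does not depend on the basis. Since $\DD$ is commutative, $\sim$ respects sums, products and scalar multiples. A nonzero element of $\Lambda$ is nonzero in some $\kappa$. So by \eqref{eq:nonzero}, $\sim$ is the graph of an isomorphism from a subalgebra of $\DD$ to a subalgebra of $I$.

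\subsection{Proof of Theorem~\ref{thm:CG}}
We show that these subalgebras are $\DD$ and $I$, by induction on $\dim\fg+\dim\fg/\fh$, over all fields at once. The case $\fh=\fg$ is trivial.

\smallskip
\emph{Suppose that some central element $z$ lies outside $\fh$.} Then $M$ and $C$ are free over $k[z]$. Their localizations to $F=k(z)$ are the objects attached to $\fg_F$ and the larger subalgebra $\fh_F+Fz$, with $\chi$ taking the vector $z$ to the scalar $z$. Localization commutes with taking invariants. So by induction $\sim$ is an isomorphism $F\otimes_{k[z]}\DD\to F\otimes_{k[z]}I$.

Let $u\sim P$ be a nonzero pair over $F$. We may take the ring in the definition to be $\Lambda[z,1/q]$, with $\Lambda\subset k$ and $q$ monic. For a residue field $\kappa$ of $\Lambda$, the identity $u^p=\Phi(P)\one$ holds at all closed points of $\kappa[z,1/q]$, and hence in $\kappa(z)\otimes_{\kappa[z]}M_\kappa$.

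Write $u=ru_0$ and $P=sP_0$ with $r,s\in k(z)$, where $u_0\in\DD$ and $P_0\in I$ are \emph{primitive}: their coefficients generate the unit ideal of $k[z]$. Enlarge $\Lambda$ so that they are primitive over $\Lambda[z]$. Apply \eqref{eq:nonzero}, for the larger subalgebra, at each value of $z$ in $\bar\kappa$. It shows that $u_0^p$ and $\Phi(P_0)\one$ are primitive over $\kappa[z]$. Since $r^pu_0^p=s^p\Phi(P_0)\one$, the function $r/s$ is constant modulo every maximal ideal of a sufficiently large $\Lambda$. So $r/s$ is constant. Hence $u\in\DD$ if and only if $P\in I$, and in that case $u\sim P$ over $k$.

\smallskip
\emph{Suppose that the centre of $\fg$ lies in $\fh$.} If $\chi$ kills a nonzero central element, divide by it; this changes nothing. Otherwise the centre is a line $kz$, with $\chi(z)=1$. Choose a non-central $y$ with $[\fg,y]=kz$. Its centralizer $\fg'$ is an ideal of codimension one. Primes will refer to the pair $(\fg',\fh\cap\fg')$. Choose $x$ with $[x,y]=z$, and take it in $\fh$ if $\fh\not\subset\fg'$.

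If $\fh\subset\fg'$, then $y$ defines elements of $\DD$ and of $I$. We have $M=\bigoplus_jx^jM'$, and the commutator with $y$ acts as $-\partial/\partial x$. As $\DD$ is commutative, $\DD=\DD'$. In the same way $I=I'$, and induction applies.

If $x\in\fh$, then $M=M'$ and $C=C'$. The operator $\ad x$ induces locally nilpotent derivations $\partial$ of $\DD'$ and $I'$, with kernels $\DD$ and $I$. The element $y$ is central in $\fg'$ and $\partial y=1$, so $\DD'=\DD[y]$ and $I'=I[y]$. Thus the primed pair satisfies the hypotheses, and by induction $\sim$ is an isomorphism $\DD'\to I'$. It commutes with $e^\partial$, which comes from an automorphism of the primed data. So it matches the fixed points of $e^\partial$, which are $\DD$ and $I$. \qed

\end{document}
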